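\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\newcommand{\X}{\mathbb X}
\newcommand{\1}{\mathbf 1}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}\newcommand{\cR}{\mathcal R}

\title{Power-saving density bounds for translation-invariant forms\\ of degree at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
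\maketitle

\begin{abstract}
Let $d\geq3$, and let $F$ be an indefinite, translation-invariant integral form of degree $d$ whose Birch rank is large in terms of $d$. We prove that a set $A\subseteq[N]$ containing no zero of $F$ with distinct coordinates satisfies
\[
|A|\ll_F N^{1-c_F}.
\]
Thus Behrend's construction has no analogue for these forms. The best bound previously available in this generality came from Szemer\'edi's theorem and was quasipolynomial. We make no assumption on the off-diagonal rank of $F$. The proof uses the circle method, the Cotlar--Stein lemma, and a weighted induction on scale that makes the residues of $A$ modulo different primes nearly independent.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central question of additive combinatorics asks how large a set of integers can be if it contains no nontrivial solution of a given equation. Call a form $F\in\Z[x_0,\ldots,x_s]$ \emph{translation-invariant} if $F(x_0+t,\ldots,x_s+t)=F(x_0,\ldots,x_s)$. Write $r_F(N)$ for the largest size of a set $A\subseteq[N]$ in which $F=0$ has no solution with pairwise distinct coordinates.

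If $F$ has one integral zero with distinct coordinates, then its affine images are also zeros, and Szemer\'edi's theorem~\cite{Sz} gives $r_F(N)=o(N)$. After the work of Gowers~\cite{Go}, Leng, Sah and Sawhney~\cite{LSS}, and OpenAI~\cite{OAP}, this argument yields a bound of the shape $N\exp(-(\log N)^{c})$. It can never yield a power saving, because Behrend~\cite{Be} constructed sets of size $N^{1-o(1)}$ with no three-term progression. This leaves open whether a nonlinear equation, which has many more solutions than these affine images, forces a power saving.

We answer this question for all forms of degree at least three and large rank. The \emph{Birch rank} $\mathfrak B(F)$ is the codimension of $\{\nabla F=0\}$ in $\C^{s+1}$. A form is \emph{indefinite} if it takes both signs on $\R^{s+1}$, as every nonzero form of odd degree does.

\begin{theorem}\label{thm:main}
For every $d\geq3$ there is a number $B_d$ with the following property. If $F$ is an indefinite, translation-invariant integral form of degree $d$ with $\mathfrak B(F)\geq B_d$, then there are $C_F,c_F>0$ such that $r_F(N)\leq C_FN^{1-c_F}$ for all $N$.
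\end{theorem}

Neither the rank condition nor the sign condition can be omitted. Behrend's sets show that $r_F(N)=N^{1-o(1)}$ for $F=(x+y-2z)^3$, and also for $F=\sum_{i\leq k}(x_i+y_i-2z_i)^4$, which has Birch rank $k$.

The translation-invariant forms are exactly the forms $G(x_1-x_0,\ldots,x_s-x_0)$, and this substitution preserves Birch rank. The theorem can therefore be read as a statement about the zeros of an arbitrary form.

\begin{cor}
Let $G\in\Z[z_1,\ldots,z_s]$ be an indefinite form of degree $d\geq3$ with $\mathfrak B(G)\geq B_d$. There is $C=C(G)$ such that, if $N\geq(2/\alpha)^C$, every $A\subseteq[N]$ of density at least $\alpha$ contains distinct integers $x,x+z_1,\ldots,x+z_s$ with $G(z)=0$. In particular, every $k$-colouring of $[N]$ contains a monochromatic configuration of this kind once $N\geq(2k)^C$.
\end{cor}

The closest earlier work concerns degree two. Keil~\cite{Ke} used the circle method to obtain the density bound $(\log\log N)^{-c}$, with $c$ absolute, for indefinite translation-invariant quadratic forms in at least $17$ variables. Zhao~\cite{Zh} treated such forms in dense sets of primes. Lott, Magyar and Ponagandla~\cite{LMP} proved a power saving for the quadratic system describing similar copies of a simplex in a lattice of large dimension. In higher degree, Smith~\cite{Sm} and Prendiville~\cite{Pr} studied special invariant systems that include linear equations; see also Henriot~\cite{He} for the diagonal quadratic system. We know of no earlier bound for general forms of degree at least three other than the one coming from Szemer\'edi's theorem.

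Power savings are also known for sets without square differences~\cite{OSq}, following the work of Green and Sawhney~\cite{GS}. That problem shares a difficulty with ours: the natural bounds for the major arcs are not summable over the denominator.

Two questions remain. Our proof uses $d\geq3$ and does not cover quadratic forms. It would also be desirable to treat systems of forms.

\section{Acknowledgments and AI disclosure}

This manuscript was written by an AI language model and has not been refereed. Ideas taken from the literature are credited where they are introduced, mainly in Section~\ref{sec:outline} and Appendix~\ref{app}.

\section{Notation and standard definitions}

\begin{itemize}
\item We put $[N]=\{1,\ldots,N\}$ and $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. Averages $\E$ and $L^p$ norms refer to uniform probability measure. We set $\|f\|_*=(\|f\|_1\|f\|_\infty)^{1/2}$, so that $\|f\|_2\leq\|f\|_*$.

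\item $\Phi$ is the symmetric $d$-linear form with $\Phi(x,\ldots,x)=d!\,F(x)$. The standard basis is $\mathbf e_0,\ldots,\mathbf e_s$, and $\Phi_i$ is the $(d-1)$-linear form $\Phi(\mathbf e_i,\cdot)$.

\item For $X\geq1$ let $H_X(\beta)=\min_{q\geq1}(q+X\|q\beta\|)$. The set $\{H_X\leq D\}\subseteq\R/\Z$ has measure at most $2D^2/X$.

\item The Ramanujan sum is $\mathfrak r_q(n)=\sum_{a\bmod q,\,(a,q)=1}e(an/q)$. An integer $q$ is \emph{powerful} if $p^2\mid q$ whenever $p\mid q$. The number $\omega(q)$ of prime divisors satisfies $C^{\omega(q)}\ll_{C,\epsilon}q^\epsilon$.

\item A \emph{density modulo $p$} is a function $w:\Z/p\Z\to[0,\infty)$ of mean one. For a power of two $P\geq2$, $\cP(P)$ is the set of primes in $[P,2P)$. Thus $P/\log P\ll|\cP(P)|\leq P$.

\item If $\Gamma$ is a $k$-linear form and $b_i$ is a $1$-bounded function independent of $t_i$, then $k$ applications of Cauchy--Schwarz give the \emph{box inequality}
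\begin{equation}\label{eq:box}
\Big|\E_t\,e(\Gamma(t_1,\ldots,t_k))\prod_{i\leq k}b_i(t)\Big|^{2^k}\leq\E_{t,t'}\,e(\Gamma(t_1-t_1',\ldots,t_k-t_k')).
\end{equation}

\item Implied constants may depend on $F$. They do not depend on the parameters $P_-$, $c$, $N$ of Section~\ref{sec:scale}. In $o(1)$ terms with $N\to\infty$, all the other parameters are fixed.
\end{itemize}

\section{Outline of the proof}\label{sec:outline}

\subsection{Setup}
We single out one variable $y=x_0$ and apply the circle method in the others. The relevant sum is
\[
S_y(\beta)=\E_{x\in[N]^s}f_1(x_1)\cdots f_s(x_s)\,e(\beta F(y,x)),
\]
where the weights $f_i$ are arbitrary.

\subsection{The minor arc estimate}
Suppose that the variables can be cut into two groups between which $F$ has large rank. Then Cauchy--Schwarz removes the weights, and one saves a large power of the denominator of $\beta$. This device appears in \cite{Li,Ke,CM,LMP}. No such cut need exist, as the example $F=\sum_i a_i(x_i-x_0)^3$ shows. Here the weights can cancel the phase completely when $\beta=a/q$ and $y$ lies in one class modulo $q$, so the saving on average over $y$ is at best $1/q$.

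Section~\ref{sec:minor} shows that this saving is always available. We attach an operator to each pair $(y,\beta)$ and prove that these operators are almost orthogonal. The comparison of two frequencies through their difference resembles the repulsion principle of Rydin Myerson~\cite{RM}.

\subsection{The induction on scale}
As in the induction on scale of \cite{LMP}, one may pass to a progression on which the density of $A$, multiplied by the $c$-th power of the length, is maximal. The density in a class modulo $q$ is then at most about $q^c$ times the average. The modulus $q$ consequently contributes at most $q^{-1+O(c)}$, but the sum of these bounds diverges.

We therefore maximize over a density $w_p$ modulo each prime as well. This produces a probability measure $\mu$ on a rescaled part of $A$, under which sums $\sum_pg_p(x\bmod p)$ are concentrated. A sampling argument then shows that $\mu$ is close to $\prod_pw_p$, with a power gain for typical moduli. Related ways of reaching near-product measures appear in \cite{RT,El}, and the sampling step is akin to that of \cite{AKK}. Large primes are handled by a moment estimate of the kind that underlies level-$d$ inequalities; compare~\cite{GS}.

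\subsection{Completing the argument}
We factor the Euler product of the densities $w_p$ out of the major arc sum. The power gain makes the remaining sum converge absolutely, and its bounded part is evaluated by Birch's theorem. A small reward included in the maximization keeps every Euler factor away from zero.

\section{Birch's estimates}

Put
\[
\mathfrak s(q)=\E_{x\in(\Z/q\Z)^{s+1}}\mathfrak r_q(F(x)),\qquad I(\theta)=\int_{[0,1]^{s+1}}e(\theta F(x))\,dx.
\]

\begin{lemma}\label{lem:birch}
Let $F$ be as in Theorem~\ref{thm:main}, with $B_d$ large. Then $\mathfrak s(q)\ll q^{-2}$, the function $I$ is integrable, and both $\mathfrak S=\sum_q\mathfrak s(q)$ and $\mathfrak J=\int_\R I$ are positive. Moreover, $F$ has $O(M^{s-d})$ zeros in $[M]^{s+1}$ with two equal coordinates.
\end{lemma}

\begin{proof}
For forms of large rank, Birch~\cite{Bi} proves the bound for $\mathfrak s(q)$, the integrability of $I$, and the expected asymptotic formula for the number of zeros in a box. Restriction to a hyperplane lowers the Birch rank by at most two, so the last assertion follows. Birch also proves that $\mathfrak S,\mathfrak J>0$ if $F$ has nonsingular zeros over each $\Q_p$ and in $(0,1)^{s+1}$.

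There is $v_d$ such that every form of degree $d$ in $v_d$ variables over any $\Q_p$ has a nontrivial zero~\cite{Wo}. If $B_d\geq v_d$, a general rational subspace of dimension $v_d$ meets the singular locus only at $0$. It thus contains a nonsingular $p$-adic zero. The real singular locus has codimension at least two, so its complement is connected. Since $F$ changes sign there, it has a nonsingular real zero, which we dilate and translate into $(0,1)^{s+1}$.
\end{proof}

\section{The minor arcs}\label{sec:minor}

\begin{proposition}\label{prop:minor}
If $B_d$ is large, the variables of $F$ can be labelled so that the following holds. For all $1\leq Q\leq N$ and all $f_1,\ldots,f_s:[N]\to\C$,
\[
N^d\,\E_{y\in[N]}\int_{H_{N^d}(\beta)\geq Q}|S_y(\beta)|\,d\beta\ll Q^{-1}\prod_{i=1}^s\|f_i\|_*.
\]
\end{proposition}

\subsection{Diagonals}
A \emph{diagonal of length $m$} for a $k$-linear form $\Gamma$ is a family of integer vectors $h_{ij}$ ($i\leq k$, $j\leq m$) such that $\Gamma(h_{1j_1},\ldots,h_{kj_k})\neq0$ exactly when $j_1=\cdots=j_k$. The following statement is proved in Appendix~\ref{app}.

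\begin{proposition}\label{prop:dich}
Let $F$ be translation-invariant of degree $d\geq3$, with $\mathfrak B(F)$ large in terms of $d$ and $m$. After relabelling the variables, there is a partition $[s]=I_1\cup I_2$ for which one of the following holds.
\begin{enumerate}
\item[(i)] $\Phi$ has a diagonal of length $m$ in the hyperplane $x_0=0$, with every $h_{1j}$ supported on $I_1$ and every $h_{2j}$ supported on $I_2$.
\item[(ii)] There are subspaces $V_1\subseteq\Q^{I_1}$ and $V_2\subseteq\Q^{I_2}$, each containing a diagonal of length $m$ for $\Phi$ and one for $\Phi_0$, such that
\[
\Phi(V_2,V_1,\ldots,V_1)=\Phi(V_1,V_2,\ldots,V_2)=0.
\]
\end{enumerate}
\end{proposition}

Suppose that a polynomial of degree $k$ has leading form $\alpha\Gamma(x,\ldots,x)/k!$ with $\Gamma$ symmetric. Substitute $x=z+\sum t_{ij}h_{ij}$, where $(h_{ij})$ is a diagonal for $\Gamma$. The terms involving all $k$ blocks $t_i=(t_{ij})_j$ then sum to $\alpha\sum_ja_jt_{1j}\cdots t_{kj}$, where $a_j=\Gamma(h_{1j},\ldots,h_{kj})\neq0$. Every other term omits a block. The next lemma therefore applies to such phases.

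\begin{lemma}\label{lem:weyl}
There is $\kappa=\kappa(d)>0$ such that the following holds for $2\leq k\leq d$. Let $a_1,\ldots,a_m$ be nonzero integers, and let each $t_{ij}$ range over an interval of between $M$ and $2M$ integers. If $b_i$ is $1$-bounded and independent of the block $t_i$, then
\[
\Big|\E_t\,e\Big(\alpha\sum_{j\leq m}a_jt_{1j}\cdots t_{kj}\Big)\prod_{i\leq k}b_i(t)\Big|\ll_{d,a_1,\ldots,a_m}\min\big(M,H_{M^k}(\alpha)\big)^{-\kappa m}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:box}, the $2^k$-th power of the left side is at most $\prod_j\E\,e(\alpha a_j\prod_i(t_{ij}-t_{ij}'))$. We use the multidimensional Weyl inequality \cite[\S1.1]{Ta}. It says that if a polynomial phase of degree $k$ in $2k$ variables has mean of modulus at least $\epsilon$ on such a box, then each coefficient $\alpha'$ of degree $k$ satisfies $\min(M,H_{M^k}(\alpha'))\ll\epsilon^{-O_d(1)}$. Apply this to each factor, noting that $H_X(\alpha)\leq|a_j|H_X(a_j\alpha)$.
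\end{proof}

\subsection{Proof of the minor arc estimate}

\begin{proof}[Proof of Proposition~\ref{prop:minor}]
Put $C=2d(d+1)$, choose $m$ with $\kappa m>2C$, and apply Proposition~\ref{prop:dich}. Write $H=H_{N^d}$ and $f(x)=\prod_if_i(x_i)$, extended by zero.

\emph{Case (i).} Write $x=z+\sum t_{ij}h_{ij}$ and average over $t\in[N]^{dm}$. Only $O(N^s)$ values of $z$ contribute, and each weight $f_l$ is independent of the block $t_1$ or of the block $t_2$. Lemma~\ref{lem:weyl} gives $S_y(\beta)\ll\min(N,H(\beta))^{-\kappa m}\prod\|f_i\|_\infty$. Its geometric mean with the trivial bound $\prod\|f_i\|_1$ is
\[
S_y(\beta)\ll\min(N,H(\beta))^{-\kappa m/2}\prod\|f_i\|_*.
\]
The set $\{\min(N,H)\leq D\}$ has measure $O(D^dN^{-d})$ for every $D\geq1$. A dyadic summation finishes this case.

\emph{Case (ii).} Put $m'=(2d-1)m$. For $a=1,2$, let $U_a:\Z^{m'}\to V_a$ send the standard basis to the vectors of the two diagonals in $V_a$. Fix $z\in\Z^s$ of size $O(N)$. For $\zeta=(y,\beta)$, let $\cK_\zeta$ be the operator on $L^2([N]^{m'})$ with kernel
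\[
\cK_\zeta(t,t')=e\big(\beta F(y,z+U_1t+U_2t')\big).
\]
Give $[N]\times\R/\Z$ its uniform probability measure, and let $\Omega$ be the subset where $H(\beta)\geq Q$. We claim that, for $\zeta\in\Omega$ and $D\geq1$,
\begin{equation}\label{eq:ao}
\operatorname{meas}\{\zeta':\|\cK_\zeta^*\cK_{\zeta'}\|\geq D^{-\kappa m}\}\ll D^CQ^{-1}N^{-d}.
\end{equation}

This is trivial unless $N$ is large and $D\leq N^{1/(2d)}$, which we assume. Let $\zeta'=(y',\beta')$ belong to the set in \eqref{eq:ao}. The norm of an operator is at most the supremum of its kernel, so there are $v,v'\in U_2[N]^{m'}$ such that
\begin{equation}\label{eq:large}
\big|\E_t\,e\big(\beta'F_1(t)-\beta F_2(t)\big)\big|\geq D^{-\kappa m},
\end{equation}
where $F_1(t)=F(y',z+U_1t+v')$ and $F_2(t)=F(y,z+U_1t+v)$. The leading form of the phase is $(\beta'-\beta)F(U_1t)$. Lemma~\ref{lem:weyl}, applied in the variables of the diagonal for $\Phi$, gives $H(\beta'-\beta)\ll D$. Hence $\beta'$ lies in a set of measure $O(D^2N^{-d})$, and
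\[
\beta'-\beta=a/r+\theta,\qquad r\leq C_1D,\qquad|\theta|\ll D/(rN^d),
\]
for a constant $C_1$.

Next we restrict $y'$. Put $M=\lfloor N/(C_1D)\rfloor$, and partition $[N]$ into progressions of difference $r$ and length between $M$ and $2M$. We can fix the variables of the diagonal for $\Phi$, and confine those of the diagonal for $\Phi_0$ to a product of such progressions, so that \eqref{eq:large} persists. Write the latter variables as $t^0+ru$, with $0\leq u_{ij}<2M$, and write the phase as $\beta(F_1-F_2)+(\beta'-\beta)F_1$.

The term $aF_1/r$ is constant modulo one. Up to a constant, $\theta F_1$ is a polynomial in $u/(2M)$ with coefficients $O(|\theta|rMN^{d-1})=O(1)$. Thus $e((\beta'-\beta)F_1)$ is a series of monomials in $u/(2M)$ whose coefficients have bounded absolute sum. Each monomial can be absorbed into the functions $b_i$ of Lemma~\ref{lem:weyl}. The polynomial $F_1-F_2$ has degree at most $d-1$. The multilinear form of its part of degree $d-1$ is
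\[
\Phi\big((y'-y)\mathbf e_0+v'-v,\ \cdot\ \big)=(y'-y)\Phi_0\quad\text{on }V_1.
\]
Lemma~\ref{lem:weyl} now gives $H_{M^{d-1}}(r^{d-1}(y'-y)\beta)\ll D$. So $h=y'-y$ satisfies
\[
\|q\beta h\|\leq\epsilon:=C_2D^dN^{1-d}
\]
for some $1\leq q\ll D^d$ and a constant $C_2$.

Fix $q$, and count the nonzero solutions with $|h|<N$. Since $d\geq3$, we have $\epsilon<1/(2N)$. If $b_h$ is the integer nearest to $q\beta h$, then $|b_hh'-b_{h'}h|<1$ for any two solutions. All the fractions $b_h/h$ are therefore equal, say with reduced denominator $q'$. It follows that $q'\mid h$ and $(|h|/q')\|qq'\beta\|\leq\epsilon$. As $H(\beta)\geq Q$, either $qq'\geq Q/2$ or $\|qq'\beta\|\geq Q/(2N^d)$. In both cases there are $O(D^dN/Q)$ solutions, including $h=0$ because $Q\leq N$. Summing over $q$, we find that $y'$ lies in a set of relative size $O(D^{2d}/Q)$. This proves \eqref{eq:ao}.

Exchanging $V_1$ and $V_2$ gives the same bound for $\cK_\zeta\cK_{\zeta'}^*$. Since $\kappa m>2C$, we obtain
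\[
\sup_{\zeta\in\Omega}\int_\Omega\big(\|\cK_\zeta^*\cK_{\zeta'}\|^{1/2}+\|\cK_\zeta\cK_{\zeta'}^*\|^{1/2}\big)\,d\zeta'\ll Q^{-1}N^{-d}.
\]
By the integral form of the Cotlar--Stein lemma \cite[Chapter~2]{Fo}, the left side bounds $\|\int_\Omega\psi(\zeta)\cK_\zeta\,d\zeta\|$ for every measurable $1$-bounded $\psi$. Choose $\psi$ with $\psi(y,\beta)S_y(\beta)=|S_y(\beta)|$, and write $x=z+U_1t+U_2t'$. As $I_1$ and $I_2$ are disjoint, $f(z+U_1t+U_2t')$ is a function of $t$ times a function of $t'$. Therefore
\[
\int_\Omega|S_y(\beta)|\,d\zeta\ll Q^{-1}N^{-d}\cdot N^{-s}\sum_z\big(\E_{t,t'}|f(z+U_1t+U_2t')|^2\big)^{1/2}\ll Q^{-1}N^{-d}\prod\|f_i\|_2,
\]
by Cauchy--Schwarz over the $O(N^s)$ contributing values of $z$.
\end{proof}

\section{The major arcs}

We keep the labelling of Proposition~\ref{prop:minor}. Let $\X=[0,1]\times\prod_p\Z_p$, with its uniform probability measure. A point $x\in\X$ has a real coordinate $x_\infty$ and a residue modulo every $q$. For signed measures $\lambda_1,\ldots,\lambda_s$ on $\X$ and $y\in\X$, put
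\[
E_{q,\theta}(y;\lambda_1,\ldots,\lambda_s)=\int_{\X^s}\mathfrak r_q(F(y,x))\,e(\theta F(y_\infty,x_\infty))\,d\lambda_1(x_1)\cdots d\lambda_s(x_s).
\]
Split $[0,1]$ into $L$ equal intervals. A \emph{$(q,L)$-cell} is the product of one of them with a class modulo $q$. Let $[\lambda]_{q,L}$ be the step function equal to $qL\,\lambda(Y)$ on each cell $Y$, and let $\|\lambda\|$ denote total variation.

\begin{lemma}\label{lem:major}
For a probability measure $\mu$ on $\X$ and positive integers $q,L,T$,
\[
\int_\X\int_{T\leq1+|\theta|<2T}|E_{q,\theta}(y;\lambda_1,\ldots,\lambda_s)|\,d\theta\,d\mu(y)\ll\frac{\|[\mu]_{q,L}\|_\infty}{qT}\prod_i\|[\lambda_i]_{q,L}\|_*+\frac{qT^2}{L}\prod_i\|\lambda_i\|.
\]
\end{lemma}

\begin{proof}
On a product of cells the integrand of $E_{q,\theta}$ varies by $O(qT/L)$. At the cost of the second term, we may thus replace each measure by its step function. Apply Proposition~\ref{prop:minor} with $Q=qT$ and $f_i(x)=[\lambda_i]_{q,L}(x/N,x)$. For large $N$, the points $\beta=a/q+\theta N^{-d}$ with $(a,q)=1$ and $T\leq1+|\theta|<2T$ are distinct, and they satisfy $H_{N^d}(\beta)=q(1+|\theta|)\geq Q$. Also $\sum_aS_y(\beta)$ is a Riemann sum for $E_{q,\theta}$ at the point $(y/N,y)$. Let $N\to\infty$.
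\end{proof}

For a density $w$ modulo $p$, define
\[
\varepsilon_p(y;w)=\E_{x\in(\Z/p\Z)^s}\mathfrak r_p(F(y,x))\prod_iw(x_i),\qquad\sigma_p(y;w)=1+\varepsilon_p(y;w).
\]
Thus $\sigma_p(y;w)/p$ is the probability that $F(y,x)\equiv0\pmod p$ when the $x_i$ are independent with density $w$. Translation invariance gives
\begin{equation}\label{eq:flat}
\sigma_p(y;1)=1+\mathfrak s(p)>0\quad\text{for every }y.
\end{equation}
In Lemma~\ref{lem:major}, take $\mu$ uniform, $d\lambda_i=w\,dx$, $q=p$, $T=1$, and let $L\to\infty$. Then $E_{p,\theta}$ is $\varepsilon_p$ times a real integral, which has modulus at least $1/2$ for small $\theta$. Hence
\begin{equation}\label{eq:local}
\E_{y\bmod p}|\varepsilon_p(y;w)|\ll p^{-1}\|w\|_\infty^{s/2}.
\end{equation}

\section{Induction on scale}\label{sec:scale}

Parameters are chosen in the following order. First $\eta>0$ is small in terms of $s$. Then $P_-$ is a power of two, large in terms of $F$. Then $c\in(0,\eta/2)$ is small in terms of $P_-$, and finally $N$ is large. Let $P_+$ be the least power of two exceeding $(\log N)^3$.

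\subsection{The extremal weight}

\begin{proposition}\label{prop:scale}
Let $A\subseteq[N]$ with $|A|\geq N^{1-c/4}$. There are integers $a$, $b\geq1$ and $M\in[N^{1/2},N]$, a probability measure $\mu$ on $\{x\in[M]:a+bx\in A\}$, and densities $w_p\leq2p^\eta$, with $w_p=1$ unless $P_-\leq p<P_+$, that have the following properties.
\begin{enumerate}
\item[(a)] Every progression $Y\subseteq[M]$ of common difference $q$ satisfies
\[
\mu(Y)\leq(|Y|/M)^{1-c}\prod_{p\mid q,\ p\geq P_-}p^{\eta/2}.
\]
\item[(b)] $\sigma_p(y;w_p)\geq1/2$ for all $p\geq P_-$ and all $y$ in the support of $\mu$.
\item[(c)] Let $P<P_+$ be a power of two exceeding a suitable absolute constant. If the functions $g_p:\Z/p\Z\to[-1,1]$ satisfy $\E\,w_pg_p=0$, then
\[
\mu\big\{x:|\E_{p\in\cP(P)}g_p(x)|>P^{-1/100}\big\}\leq\exp(-P^{1/5}).
\]
\end{enumerate}
\end{proposition}

We view $\mu$ as a measure on $\X$ through $x\mapsto(x/M,x)$. Property (a) implies
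\begin{equation}\label{eq:spread}
\mu(\{x\})\leq M^{c-1},\qquad\|[\mu]_{q,L}\|_\infty\leq2(qL)^\eta\quad(qL\leq M).
\end{equation}

\begin{proof}
For $p\in\cP(P)$ put $\tau_p=P^{-3/4}$ and $\rho_p=P^{-7/8}$. A \emph{state} consists of a progression $a+b[M]\subseteq[N]$ with $b\geq1$, a density $w_p$ for each prime in $[P_-,P_+)$, and a set $\mathcal S$ of these primes such that $w_p\leq2p^\eta$ for $p\in\mathcal S$. Its \emph{weight} is
\[
f(x)=\1_A(a+bx)\prod_{P_-\leq p<P_+}w_p(x)^{\tau_p}\prod_{p\in\mathcal S}\exp(\rho_p)\,\1_{\sigma_p(x;w_p)\geq1/2},
\]
and its \emph{score} is $M^{c-1}\sum_{x\in[M]}f(x)$. The score is upper semicontinuous in the densities, which range over a compact set. So there is a state of maximal score. Let $\mu$ be proportional to its weight.

Since $w_p\leq p$, we have $\log f\leq\sum_p(\tau_p\log p+\rho_p)=O(P_+^{1/4})=o(\log N)$. The maximal score is thus at most $M^cN^{o(1)}$. The state with progression $[N]$, all $w_p=1$ and $\mathcal S=\emptyset$ has score at least $N^{3c/4}$. Hence $M\geq N^{1/2}$.

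(a) Write $Y=a'+q[M']$ and form a new state on $a+ba'+bq[M']$. For $p\nmid q$ use the density $w_p'(x)=w_p(a'+qx)$. Homogeneity and translation invariance give $\sigma_p(x;w_p')=\sigma_p(a'+qx;w_p)$. For $p\mid q$ use $w_p'=1$ and remove $p$ from $\mathcal S$. Each such prime in $[P_-,P_+)$ costs a factor of at most $p^{\tau_p}\exp(\rho_p)\leq p^{\eta/2}$. Comparing scores gives (a), and with it \eqref{eq:spread}.

(b) We show that $\mathcal S$ contains every prime in $[P_-,P_+)$, which also proves $w_p\leq2p^\eta$. Suppose that $p\notin\mathcal S$. As a function of $w_p$, the score has the form $\sum_{u\bmod p}\nu(u)w_p(u)^{\tau_p}$ with $\nu\geq0$. By the equality case of H\"older's inequality, it is maximal only when $\nu w_p^{\tau_p}$ is proportional to $w_p$. Hence $w_p=[\mu]_{p,1}\leq2p^\eta$. By \eqref{eq:local},
\[
\mu\{y:\sigma_p(y;w_p)<1/2\}\leq2\int|\varepsilon_p(y;w_p)|\,d\mu(y)\ll p^{-1+(s+1)\eta},
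\]
and so this measure is at most $\rho_p/2$. Adding $p$ to $\mathcal S$ then multiplies the score by at least $\exp(\rho_p)(1-\rho_p/2)>1$, a contradiction. For $p\geq P_+$, (b) follows from \eqref{eq:flat} and Lemma~\ref{lem:birch}.

(c) Put $\vartheta=P^{-1/100}$, and suppose first that $P\geq P_-$. Remove the primes of $\cP(P)$ from $\mathcal S$ and replace their densities by $w_p(1+\vartheta g_p/2)$. Maximality gives
\[
\int\prod_{p\in\cP(P)}(1+\vartheta g_p/2)^{\tau_p}\,d\mu\leq\exp(P^{1/8}).
\]
We have $\log(1+u)\geq u-u^2$ for $|u|\leq1/2$. Where $\E_pg_p>\vartheta$, the logarithm of the integrand is therefore at least $P^{-3/4}|\cP(P)|\vartheta^2/4\gg P^{23/100}/\log P$. Apply Markov's inequality, and repeat with $-g_p$.

If $P<P_-$, put $W=\prod_{p<P_-}p$. Since $c$ is small, (a) shows that each class modulo $W$ has $\mu$-measure at most $2/W$. In this case (c) follows from Hoeffding's inequality.
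\end{proof}

\subsection{Independence of the residues}

Fix the data of Proposition~\ref{prop:scale}, and put $Q=M^{10^{-5}/s}$. For a signed measure $\lambda$ on $\X$, form $W_p\lambda$ by integrating out the $\Z_p$-coordinate and replacing it with an independent coordinate of density $w_p$. Put $\Delta_p=\mathrm{Id}-W_p$. These operators commute, and for squarefree $r$ we write $W_r$ and $\Delta_r$ for their products over $p\mid r$.

\begin{lemma}\label{lem:gain}
Let $R\leq Q$ be a power of two, and let $q_0,L$ be positive integers with $q_0L\leq R^{20s}$. Then
\[
\sum_r\|[\Delta_r\mu]_{q_0r,L}\|_1\ll R^{1-1/1000},
\]
where $r$ runs over the squarefree integers in $[R,2R)$ coprime to $q_0$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large in terms of $s$. In this proof $o(1)$ refers to $R\to\infty$. By duality, $\|[\Delta_r\mu]_{q_0r,L}\|_1=2^{\omega(r)}\int G_r\,d\mu$, where $G_r$ is $2^{-\omega(r)}$ times the image of a sign function under the adjoint of $\Delta_r$. Thus $G_r$ is a real $1$-bounded function of the $(q_0,L)$-cell and the residues modulo the primes $p\mid r$. It has $w_p$-mean zero in each of these residues.

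Say that $r=p_1\cdots p_u$ has \emph{type} $(P_1,\ldots,P_u)$ if $p_j\in\cP(P_j)$ and $P_1\leq\cdots\leq P_u$. The standard bound for the partition function shows that $R^{o(1)}$ types occur. For each of them $2^u=R^{o(1)}$ and $R^{3/4}\leq\prod P_j<2R$. Fix a type. For $\mathbf p\in\prod_j\cP(P_j)$, put $G_{\mathbf p}=G_{p_1\cdots p_u}$ if this product is one of the integers $r$ in the sum, and $G_{\mathbf p}=0$ otherwise. The type contributes at most $R^{1+o(1)}\Theta$, where
\[
\Theta=\E_{\mathbf p}\int G_{\mathbf p}\,d\mu.
\]
Put $Y=(\log R)^{100}$. Call an index $j$ \emph{large} if $P_j\geq P_+$. Call any other index \emph{small} if $P_j<Y$, and \emph{medium} if $P_j\geq Y$. For one of the three classes, the product of the $P_j$ is at least $R^{1/4}$.

\emph{Small indices.} In this case each $r$ of the given type has a squarefree divisor $r'\geq R^{1/4}$ composed of primes below $2Y$. The number of such $r$ is at most
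\[
2R\sum_{r'}\frac1{r'}\leq2R^{1-1/800}\prod_{p<2Y}\big(1+p^{-199/200}\big)=R^{1-1/800+o(1)},
\]
and each contributes at most $2^u$. This suffices.

In the other two cases we fix the primes outside the chosen class, and bound the remaining average, still called $\Theta$. Renumber the chosen indices as $1,\ldots,v$, keeping their order. Let $z(x)$ record the $(q_0,L)$-cell of $x$ and its residues modulo the fixed primes. We may assume that $z$ takes at most $R^{22s}$ values, since otherwise all the $G_{\mathbf p}$ vanish.

\emph{Medium indices.} Draw $x$ from $\mu$. Independently, for each $j\leq v$, draw a list $\mathcal L_j$ of $\lceil P_j^{1/10}\rceil$ independent uniform primes from $\cP(P_j)$. Let $G^{(0)}(z;(p_l,y_l)_{l\geq1})$ be the value of $G_{\mathbf p}$ at $z$ and the residues $y_l\bmod p_l$, and define
\[
G^{(j)}\big(z;(p_l,y_l)_{l>j}\big)=\E_{p\in\mathcal L_j}G^{(j-1)}\big(z;(p,x\bmod p),(p_l,y_l)_{l>j}\big).
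\]
These random functions keep the mean-zero property in each remaining $y_l$, and $\Theta$ is the expectation of $G^{(v)}(z(x))$. We claim that
\begin{equation}\label{eq:step}
\|G^{(j)}\|_\infty\leq2P_j^{-1/100}\|G^{(j-1)}\|_\infty
\end{equation}
with probability at least $1-R^{-2}$.

Write $P=P_j$, so that $u\ll\log R\leq P^{1/100}$. The function $G^{(j)}$ has at most $R^{30s}\leq\exp(P^{1/50})$ arguments. Condition on $\mathcal L_1,\ldots,\mathcal L_{j-1}$. Then $G^{(j-1)}$ is determined by the residues of $x$ modulo the listed primes, so it is one of at most $\exp(P^{1/8})$ functions. Apply Proposition~\ref{prop:scale}(c) to each nonzero one, divided by its supremum, at each argument. Outside an event of probability $\exp(P^{1/8}+P^{1/50}-P^{1/5})$, all the complete averages over $p\in\cP(P)$ have modulus at most $P^{-1/100}\|G^{(j-1)}\|_\infty$.

Now condition on $x$ as well. By Hoeffding's inequality, the averages over $\mathcal L_j$ differ from the complete averages by at most the same amount, outside an event of probability $2\exp(P^{1/50}-P^{2/25}/2)$. The two exceptional probabilities total at most $\exp(-P^{1/20})\leq R^{-2}$, which proves the claim.

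Multiplying the inequalities \eqref{eq:step} gives $|\Theta|\leq2^uR^{-1/400}+uR^{-2}$, which suffices.

\emph{Large indices.} Here $w_p=1$ for the primes being averaged. Put $G(z,x)=\E_{\mathbf p}G_{\mathbf p}(z,x)$, and let $k$ be the largest even integer with $(2R)^k\leq M^{1/2}$. Then $k\geq\log M/(5\log R)\geq2\cdot10^4s$ and $kv\leq\log M$. By H\"older's inequality and \eqref{eq:spread},
\[
|\Theta|^k\leq M^c\sum_z\E_{x\in[M]}G(z,x)^k.
\]
Expand $G^k$ as an average over $kv$ independent random primes. Each term is $1$-bounded and has period at most $M^{1/2}$, so its mean over $[M]$ is within $O(M^{-1/2})$ of its mean over a period. The latter vanishes unless every prime drawn occurs at least twice. Summing over the patterns of coincidence, we see that this event has probability at most
\[
(kv)^{kv}\prod_{j\leq v}|\cP(P_j)|^{-k/2}\leq\prod_{j\leq v}P_j^{-k/8}\leq R^{-k/32},
\]
where we used $kv\leq\log M\leq P_j^{1/3}$. Since $M^{-1/2}\leq R^{-k}$, we conclude that
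\[
\Theta\ll(M^cR^{22s})^{1/k}R^{-1/32}\leq R^{5c+1/500-1/32}\leq R^{-1/100}.\qedhere
\]
\end{proof}

\section{Completing the argument}

\subsection{Summing the major arc estimate}

Write $\varepsilon_p(y)=\varepsilon_p(y;w_p)$ and $\sigma_p(y)=\sigma_p(y;w_p)$. For any $q$, let $\varepsilon_q$ and $\sigma_q$ be their products over the primes dividing $q$.

Factor $q=q_0q_1$, with $q_0$ powerful, $q_1$ squarefree and $(q_0,q_1)=1$. In each argument of $E_{q,\theta}(y;\mu,\ldots,\mu)$, insert $\mathrm{Id}=\prod_{p\mid q_1}(W_p+\Delta_p)$. A prime at which every argument receives $W_p$ splits off the factor $\varepsilon_p(y)$, because $\mathfrak r_q$ is multiplicative in $q$. Hence
\begin{equation}\label{eq:expand}
E_{q,\theta}(y;\mu,\ldots,\mu)=\sum_{r\mid q_1}\varepsilon_{q_1/r}(y)\,\cR_{q_0,r,\theta}(y),
\end{equation}
where
\[
\cR_{q_0,r,\theta}(y)=\sum_{\operatorname{lcm}(r_1,\ldots,r_s)=r}E_{q_0r,\theta}\big(y;\Delta_{r_1}W_{r/r_1}\mu,\ldots,\Delta_{r_s}W_{r/r_s}\mu\big).
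\]
Put $\xi=(q_0,r,\theta)$ and $|\xi|=q_0r(1+|\theta|)$. The symbol $\int d\xi$ means summation over powerful $q_0$ and squarefree $r$ coprime to $q_0$, together with integration over $\theta\in\R$. Let $\delta=10^{-4}/s$.

\begin{lemma}\label{lem:sum}
We have $\displaystyle\int\int_{|\xi|<Q}|\xi|^{2\delta}|\cR_\xi(y)|\,d\xi\,d\mu(y)\ll1$.
\end{lemma}

\begin{proof}
Fix $q_0$ and powers of two $R,T\geq1$ with $X=q_0RT<Q$. Consider the range $R\leq r<2R$, $T\leq1+|\theta|<2T$. Apply Lemma~\ref{lem:major} with $q=q_0r$, $L=X^4$ and $\lambda_i=\Delta_{r_i}W_{r/r_i}\mu$. By \eqref{eq:spread} and the bound $w_p\leq2p^\eta$, the step functions of $\mu$ and the $\lambda_i$ are $O(X^{7\eta})$. Moreover
\[
\|[\lambda_i]_{q,L}\|_1=\alpha(r_i):=\|[\Delta_{r_i}\mu]_{q_0r_i,L}\|_1\leq\|\lambda_i\|\leq2^{\omega(r)}.
\]
There are at most $2^{s\omega(r)}$ tuples $(r_i)$, and each has an entry of size at least $R^{1/s}$. The integral of $|\cR_\xi(y)|$ over our range is therefore
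\begin{equation}\label{eq:dyadic}
\ll X^{O_s(\eta)}\sum_r\Big(X^{-1}\sum_{r'\mid r,\ r'\geq R^{1/s}}\alpha(r')^{1/2}+X^{-2}\Big).
\end{equation}

The trivial bound for this is $X^{O_s(\eta)}(q_0T)^{-1}$, which we use if $R\leq q_0T$ or $R\leq4^s$. Otherwise $q_0L\leq R^{10}$, and Lemma~\ref{lem:gain} applies to every dyadic range $R'\leq r'<2R'$ that occurs. With Cauchy--Schwarz it gives $\sum_{r'}\alpha(r')^{1/2}\ll(R')^{1-1/2000}$. Each $r'$ divides at most $2R/R'$ of the integers $r$, so we gain a factor $R^{-1/(2000s)}$ over the trivial bound. In all cases \eqref{eq:dyadic} is
\[
\ll X^{O_s(\eta)}(q_0T)^{-3/4}R^{-1/(2000s)}.
\]
Multiply by $X^{2\delta}$ and sum over $q_0,R,T$. The sum converges for small $\eta$, since $\sum q_0^{-2/3}$ converges over the powerful numbers.
\end{proof}

\subsection{Positivity of the count}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that every $A\subseteq[N]$ with $|A|\geq N^{1-c/4}$ contains a zero of $F$ with distinct coordinates. Apply Proposition~\ref{prop:scale}. For $y$ in the support of $\mu$, put
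\[
\Lambda(y)=M^d\mu^{\otimes s}\{x\in[M]^s:F(y,x)=0\}.
\]
The set $\{H_{M^d}<Q\}$ is the disjoint union of the arcs $\beta=a/q+\theta M^{-d}$ with $(a,q)=1$ and $q(1+|\theta|)<Q$. By orthogonality,
\[
\Lambda(y)=\sum_q\int_{q(1+|\theta|)<Q}E_{q,\theta}(y;\mu,\ldots,\mu)\,d\theta+\Lambda^{\mathfrak m}(y),
\]
where $\Lambda^{\mathfrak m}$ is the contribution of the remaining $\beta$. Proposition~\ref{prop:minor} with $f_i=M\mu$, together with \eqref{eq:spread}, gives
\begin{equation}\label{eq:minorfinal}
\int|\Lambda^{\mathfrak m}|\,d\mu\ll M^{c(s+1)}Q^{-1}\leq Q^{-1/2}.
\end{equation}

\emph{Extracting the Euler product.} Put $\Pi(y)=\prod_p\sigma_p(y)$ and $\Xi(y)=\exp(\sum_pp^\delta|\varepsilon_p(y)|)$. By Proposition~\ref{prop:scale}(b), \eqref{eq:flat} and Lemma~\ref{lem:birch}, we have $\sigma_p(y)\gg1$ for all $p$, and $\sigma_p(y)\geq1/2$ outside a finite set of primes depending only on $F$. Thus
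\begin{equation}\label{eq:sigma}
\Pi(y)\gg\Xi(y)^{-2},\qquad\sigma_{q_0r}(y)^{-1}\ll2^{\omega(q_0r)}\ll|\xi|^\delta.
\end{equation}
We use \eqref{eq:local} and \eqref{eq:spread} for $p<P_+$, and $\varepsilon_p\ll p^{-2}$ for $p\geq P_+$. They give
\begin{equation}\label{eq:Xi}
\int\log\Xi\,d\mu\ll P_+^{2\delta}\ll(\log N)^{1/4}.
\end{equation}

Insert \eqref{eq:expand} into the major arc sum. The coefficient of $\cR_\xi(y)$ is the sum of $\varepsilon_{r'}(y)$ over squarefree $r'<Q/|\xi|$ coprime to $q_0r$. The complete sum is $\Pi(y)/\sigma_{q_0r}(y)$, and the omitted terms total at most $(|\xi|/Q)^\delta\,\Xi(y)$. Therefore
\[
\Lambda(y)=\Pi(y)\Sigma(y)+O\Big(Q^{-\delta}\,\Xi(y)\int_{|\xi|<Q}|\xi|^\delta|\cR_\xi(y)|\,d\xi\Big)+\Lambda^{\mathfrak m}(y),
\]
where
\[
\Sigma(y)=\int_{|\xi|<Q}\frac{\cR_\xi(y)}{\sigma_{q_0r}(y)}\,d\xi.
\]
Apply Markov's inequality to \eqref{eq:minorfinal}, \eqref{eq:Xi} and Lemma~\ref{lem:sum}. Outside a set of $\mu$-measure $o(1)$, we obtain
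\begin{equation}\label{eq:asym}
\Pi(y)\geq M^{-o(1)},\qquad\Lambda(y)=\Pi(y)\Sigma(y)+O(Q^{-\delta/2}).
\end{equation}

\emph{Evaluating $\Sigma$.} For an integer $K$, let $\Sigma_K$ be the part of $\Sigma$ with $|\xi|<K$. Lemma~\ref{lem:sum} and \eqref{eq:sigma} give
\begin{equation}\label{eq:tail}
\int|\Sigma-\Sigma_K|\,d\mu\ll K^{-\delta},
\end{equation}
with a constant independent of $P_-$, $c$ and $N$.

Suppose that $P_->K$. Then every prime occurring in $\Sigma_K$ has $w_p=1$, and $\Sigma_K\ll_K1$. For fixed $L$, Proposition~\ref{prop:scale}(a) bounds the measure of each $(K!,L)$-cell by $((K!L)^{-1}+M^{-1})^{1-c}$. So the image of $\mu$ in $[0,1]\times\Z/K!\Z$ tends weakly to the uniform measure as $c\to0$ and $N\to\infty$. The uniform measure is annihilated by $\Delta_p$ when $w_p=1$, so only $r=1$ survives in the limit. Thus $\int\Sigma_K\,d\mu$ tends to
\[
\mathfrak c_K=\sum_{q_0\text{ powerful}}\frac{\mathfrak s(q_0)}{\prod_{p\mid q_0}(1+\mathfrak s(p))}\int_{q_0(1+|\theta|)<K}I(\theta)\,d\theta.
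\]
By Lemma~\ref{lem:birch}, as $K\to\infty$ this converges to
\[
\mathfrak c=\mathfrak S\mathfrak J\prod_p(1+\mathfrak s(p))^{-1}>0.
\]

Choose $K$, depending only on $F$, so that $\mathfrak c_K\geq3\mathfrak c/4$ and the left side of \eqref{eq:tail} is at most $\mathfrak c/4$. Then choose $P_->K$, $c$ and $N$ in this order. The function $\Sigma_K-|\Sigma-\Sigma_K|$ is at most $\Sigma$, is bounded above in terms of $F$, and has mean at least $\mathfrak c/3$. Hence $\Sigma\geq\mathfrak c/6$ on a set of $\mu$-measure $\gg1$.

Since $\Lambda\geq0$, \eqref{eq:asym} now gives $\int\Lambda\,d\mu\geq M^{-o(1)}$. By \eqref{eq:spread}, at least $M^{(s+1)(1-c)-d-o(1)}$ zeros of $F$ have all their coordinates in the support of $\mu$. For $c<1/(s+1)$, Lemma~\ref{lem:birch} shows that one of them has distinct coordinates. Its image under $x\mapsto a+bx$ is a zero of $F$ in $A$. The theorem follows with $c_F=c/4$.
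\end{proof}

\appendix
\section{Constructing the diagonals}\label{app}

\subsection{Rank preliminaries}

Let $\Gamma$ be a $k$-linear form with $k\geq2$. Its \emph{rank} $\rk\Gamma$ is its partition rank over $\C$: the least number of terms in an expression of $\Gamma$ as a sum of products of two multilinear forms in complementary nonempty sets of arguments. Rank is subadditive and does not increase under linear substitutions in the arguments. It drops by at most $kl$ on restriction to a subspace of codimension $l$.

The \emph{geometric rank} $\gr\Gamma$ is the codimension of $\{(h_1,\ldots,h_{k-1}):\Gamma(h_1,\ldots,h_{k-1},\cdot)=0\}$. We use the inequalities
\[
\gr\Gamma\leq\rk\Gamma\leq(2^{k-1}-1)\gr\Gamma;
\]
see \cite{KMZ} and \cite[Corollary~3]{CoM}. A form with a diagonal of length $m$ has rank at least $m$, since $\sum_{j\leq m}a_jt_{1j}\cdots t_{kj}$ has geometric rank $m$. Intersecting with the subspace $h_1=\cdots=h_{d-1}$ shows that $\mathfrak B(F)\leq\gr\Phi\leq\rk\Phi$.

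Results like the next lemma are known; see~\cite{CY}. We include a proof over $\Q$.

\begin{lemma}\label{lem:diag}
A rational $k$-linear form $\Gamma$ whose rank is large in terms of $k$ and $m$ has a diagonal of length $m$. If its domain is a coordinate space, each vector can be taken to have at most $m^{k-1}$ nonzero coordinates.
\end{lemma}

\begin{proof}
Take $\Gamma$ integral on $(\Z^n)^k$, and suppose that a diagonal of length less than $m$ cannot be extended. Substitute its vectors into nonempty proper sets of arguments. This produces at most $m^k$ multilinear forms, each in a nonempty proper subset of $h_1,\ldots,h_k$. The form $\Gamma$ vanishes on the set $Z$ of their common integer zeros.

Let $p$ be a large prime, and identify $\mathbb F_p^n$ with $\{h\in\Z^n:\|h\|_\infty<p/2\}$. Choose $h_1,\ldots,h_k$ in turn. Each of our forms imposes a homogeneous linear condition, with coefficients $O(p^{k-1})$, on the last vector it involves. By the pigeonhole principle, $l$ such conditions hold for a proportion $\gg p^{-kl}$ of the vectors. So $Z$ has density $\gg p^{-km^k}$ in $(\mathbb F_p^n)^k$. The function $\1_Z$ is a product of functions that each omit a variable, and \eqref{eq:box} gives
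\[
p^{-2^kkm^k}\ll\big|\E\,\1_Z\,e(\Gamma/p)\big|^{2^k}\leq\E\,e(\Gamma/p)\ll p^{-\gr\Gamma}.
\]
The last step counts points modulo $p$ on the variety defining $\gr\Gamma$. The implied constants do not depend on $p$, so $\gr\Gamma\leq2^kkm^k$. This contradicts the hypothesis.

For the second assertion, note that each vector of a diagonal matters only through the values of $m^{k-1}$ linear forms. Replace the vectors one at a time by rational vectors with the same values and at most $m^{k-1}$ nonzero coordinates, and clear denominators.
\end{proof}

The next lemma is related to the work of Gowers and Karam~\cite{GK} on restricted alphabets. Its dimension count is of the kind used in~\cite{BDLZ}. Write $\1_J$ for the indicator vector of a set $J$ of coordinates.

\begin{lemma}\label{lem:boolean}
If $d\geq3$ and $\rk\Phi$ is large in terms of $d$ and $\rho$, then $\rk\Phi(\1_J,\cdot)>\rho$ for some $J$.
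\end{lemma}

\begin{proof}
Put $k=d-1$, and let $l$ be large in terms of $k$ and $\rho$. Take a diagonal for $\Phi$ indexed by $j=(j_1,\ldots,j_k)\in[l]^k$. Put $u_{i,a}=\sum_{j:j_i=a}h_{i+1,j}$, and define the $k$-tensor
\[
\pi(v)=\big(\Phi(v,u_{1,a_1},\ldots,u_{k,a_k})\big)_{a\in[l]^k}.
\]
Then $\rk\pi(v)\leq\rk\Phi(v,\cdot)$. Also $\pi(h_{1j})$ is a nonzero multiple of the $j$-th basis tensor, so $\pi$ maps onto $\C^{l^k}$. Choose a basis from among the $\pi(\mathbf e_i)$. In the resulting coordinates, the tensors $\pi(\1_J)$ include all of $\{0,1\}^{l^k}$.

The tensors of rank at most $\rho$ lie in the image of a quadratic map in $D\leq2^k\rho l^{k-1}$ variables. If this image contained the cube, the $2^{l^k}$ multilinear monomials in the coordinates would pull back to linearly independent polynomials of degree at most $2l^k$. Then $2^{l^k}\leq(2l^k+1)^D$, which is false for large $l$.
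\end{proof}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Proposition~\ref{prop:dich}]
Let $\rho$ be an integer, large in terms of $d$ and $m$. For a set $J$ of coordinates, let $x_J$ be the projection of $x$ to $J$, and put $\Psi_J(x,y,\ldots)=\Phi(x_J,y_{J^c},\ldots)$. Suppose that some $\Psi_J$ has rank greater than $\rho$. Apply Lemma~\ref{lem:diag} to its restriction to $x_0=0$, and project the vectors $h_{1j}$ to $J$ and the vectors $h_{2j}$ to $J^c$. This gives (i). From now on assume that $\rk\Psi_J\leq\rho$ for all $J$.

We claim that $\rk\Phi_i>\rho$ for some $i$. Suppose otherwise. Translation invariance says that $\Phi(\1_J,\cdot)=-\Phi(\1_{J^c},\cdot)$, and hence
\[
\Phi(\1_J,\cdot)=\Psi_J(\1_J,\cdot)-\Psi_{J^c}(\1_{J^c},\cdot).
\]
By Lemma~\ref{lem:boolean}, there is thus a set $J$ with $\rk\Psi_J(\1_J,\cdot)\geq4^{\rho+1}\rho$. Adding one element to a subset $J'\subseteq J$ changes $\rk\Psi_J(\1_{J'},\cdot)$ by at most $\rho$. So there are vectors $v_1,\ldots,v_{\rho+1}$ with
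\[
4^a\rho\leq\rk\Psi_J(v_a,\cdot)\leq(4^a+1)\rho.
\]
By subadditivity, $\rk\Psi_J(v,\cdot)>\rho$ for every nontrivial complex combination $v$ of the $v_a$. On the other hand, $\Psi_J$ is a sum of at most $\rho$ products. Some nontrivial combination $v$ is annihilated by all the factors that are linear forms in the first argument alone. For this $v$ we have $\rk\Psi_J(v,\cdot)\leq\rho$, a contradiction.

Relabel so that $\rk\Phi_0>\rho$. Let $m_1$ be large in terms of $d$ and $m$, with $\rho$ large in terms of $m_1$. Lemma~\ref{lem:diag} gives diagonals of length $m_1$ for $\Phi$ and $\Phi_0$, supported on a set $I_1\subseteq[s]$ of size at most $2dm_1^d$. Put $I_2=[s]\setminus I_1$. The subspace
\[
\{v\in\Q^{I_2}:\Phi(v,\Q^{I_1},\ldots,\Q^{I_1})=0\}
\]
has codimension bounded in terms of $d$ and $m_1$. It therefore contains diagonals of length $m$ for both $\Phi$ and $\Phi_0$. Let $V_2$ be their span, and put
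\[
V_1=\{v\in\Q^{I_1}:\Phi(v,V_2,\ldots,V_2)=0\}.
\]
This has codimension at most $(2dm)^{d-1}$ in $\Q^{I_1}$. Both $\Phi$ and $\Phi_0$ thus have rank at least $m_1-d(2dm)^{d-1}$ on $V_1$, and a last application of Lemma~\ref{lem:diag} gives (ii).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKK} S. Arora, D. Karger and M. Karpinski, \emph{Polynomial time approximation schemes for dense instances of NP-hard problems}, J. Comput. System Sci. 58 (1999), 193--210.
\bibitem{Be} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.
\bibitem{BDLZ} A. Bik, J. Draisma, A. Lampert and T. Ziegler, \emph{Strength and partition rank under limits and field extensions}, arXiv:2502.10007.
\bibitem{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.
\bibitem{CY} Q. Chen and K. Ye, \emph{Bounds for geometric rank in terms of subrank}, arXiv:2506.16132.
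\bibitem{CoM} A. Cohen and G. Moshkovitz, \emph{Partition and analytic rank are equivalent over large fields}, Duke Math. J. 172 (2023); arXiv:2102.10509.
\bibitem{CM} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. 198 (2014), 701--737.
\bibitem{El} R. Eldan, \emph{Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations}, Geom. Funct. Anal. 28 (2018), 1548--1596.
\bibitem{Fo} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.
\bibitem{Go} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.
\bibitem{GK} W. T. Gowers and T. Karam, \emph{Equidistribution of high-rank polynomials with variables restricted to subsets of $\mathbb F_p$}, arXiv:2209.04932.
\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
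\bibitem{He} K. Henriot, \emph{Logarithmic bounds for translation-invariant equations in squares}, arXiv:1409.4501.
\bibitem{Ke} E. Keil, \emph{Translation invariant quadratic forms in dense sets}, arXiv:1308.6680.
\bibitem{KMZ} S. Kopparty, G. Moshkovitz and J. Zuiddam, \emph{Geometric rank of tensors and subrank of matrix multiplication}, Discrete Anal. (2023).
\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.
\bibitem{Li} J. Liu, \emph{Integral points on quadrics with prime coordinates}, Monatsh. Math. 164 (2011), 439--465.
\bibitem{LMP} A. Lott, \'A. Magyar and N. R. Ponagandla, \emph{Power-saving density bounds for $K$-point configurations in $\Z^d$}, arXiv:2609.13126.
\bibitem{OSq} OpenAI, \emph{A power saving for square-difference-free sets}, preprint (2026), github.com/openai/math.
\bibitem{OAP} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint (2026), github.com/openai/math.
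\bibitem{Pr} S. Prendiville, \emph{Solution-free sets for sums of binary forms}, arXiv:1110.1999.
\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA 2012, 373--387.
\bibitem{RM} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018), 205--235.
\bibitem{Sm} M. L. Smith, \emph{On solution-free sets for simultaneous diagonal polynomials}, arXiv:1010.1575.
\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements in arithmetic progression}, Acta Arith. 27 (1975), 199--245.
\bibitem{Ta} T. Tao, \emph{Higher order Fourier analysis}, American Mathematical Society, 2012.
\bibitem{Wo} T. D. Wooley, \emph{On the local solubility of Diophantine systems}, Compositio Math. 111 (1998), 149--165.
\bibitem{Zh} L. Zhao, \emph{Translation invariant quadratic forms and dense sets of primes}, Trans. Amer. Math. Soc. 375 (2022), 725--752.
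\end{thebibliography}

\end{document}
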